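\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ineq}[thm]{Inequality}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Hyperelliptic curves of large genus]{Almost all hyperelliptic curves of large genus have no rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $g\geq 319$, and consider the curves $y^2=f(x,z)$ of genus $g$, where $f$ has integer coefficients of size at most $B$. We show that the proportion of these curves with a rational point is asymptotic to an explicit multiple of $B^{-1/2}$. In particular, $100\%$ of them have no rational point. We also show that $100\%$ of the monic odd degree hyperelliptic curves of genus $g$ have only one rational point. The proofs rest on the $abc$ inequality for algebraic numbers of bounded degree, a proof of which was announced in 2026. From it we deduce that, in every genus $g\geq 2$, the rational points of $y^2=f(x,z)$ have height $O_g(B^{160})$.
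\end{abstract}

\maketitle

\section{Introduction}

Let $f(x,z)$ be a binary form of degree $2g+2$ whose coefficients are random integers in $[-B,B]$, and let $a$ and $b$ be coprime integers of size about $H$. Then $f(a,b)$ has size about $BH^{2g+2}$, so it ought to be a square with probability about $B^{-1/2}H^{-g-1}$. For $g\geq 2$, the sum of these probabilities over all $(a,b)$ has order $B^{-1/2}$. One therefore expects the curve $y^2=f(x,z)$ to have a rational point only very rarely. Stoll \cite[Conjecture~1]{St} conjectured a precise asymptotic formula of this kind in genus two, following a conjecture of Poonen and Voloch \cite{PV} for hypersurfaces. In the same spirit, Bhargava and Gross \cite{BG} predicted that $100\%$ of the odd degree hyperelliptic curves of a given genus $g\geq2$ have only one rational point.

In this paper we deduce these predictions, in every genus $g\geq 319$, from the $abc$ inequality for algebraic numbers of bounded degree. Theorem~\ref{main} is the analogue of Stoll's formula, with a power saving in the error term, and Theorem~\ref{monic} treats monic curves of odd and of even degree. The closest earlier results come from Selmer group averages. Bhargava \cite{Bh} showed that the curves without a rational point have lower density $1-o(2^{-g})$ as $g\to\infty$. Poonen and Stoll \cite{PS2} and Shankar and Wang \cite{SW} obtained lower densities $1-O(g2^{-g})$ for the two monic families. These results do not use $abc$, but they do not give density one in any fixed genus. For the quadratic twists of a single curve, a density one result was deduced from $abc$ by Granville \cite{Gr}.

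Our main step is Theorem~\ref{height}, which bounds the height of a rational point by $O_g(B^{160})$. Stoll \cite[Conjecture~3]{St} conjectured a polynomial bound in genus two. Elkies' deduction of the Mordell Conjecture from $abc$ \cite{El} does not give one, because it uses a Belyi map whose degree depends on the curve. Alp\"oge and an anonymous collaborator have recently announced a polynomial bound for plane curves of degree $d$ and genus at least two, with exponent $(15d)^{2\cdot 10^9}$ (see \cite[Assumption~1]{As}). Our counting argument needs an exponent smaller than about $g/2$, and so it matters that $160$ does not depend on $g$. The geometry behind our bound is a variant of the theorem of Bogomolov and Tschinkel \cite{BT} that every hyperelliptic curve has an \'etale cover which dominates one fixed curve of genus two. The identities we use also resemble those in Siegel's treatment of integral points \cite{Si}. The construction involves only five roots of $f$ at a time, and we show that, on average, five roots account for only a fraction $5/(2g+2)$ of the logarithm of the discriminant.

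The form of $abc$ that we need is Inequality~\ref{abc} below, which was conjectured by Vojta. A proof of the $abc$ conjecture over number fields was announced by OpenAI in 2026 (see \cite{BB}), and a proposed proof of Vojta's height inequality for points of bounded degree on curves is reported in \cite{Cu}; see \cite{To} for another application. We know these announcements only through the papers just cited and have not checked their proofs, so we carry Inequality~\ref{abc} as an explicit hypothesis. It is the only one. In particular, we use no case of the conjectures of Lang or Vojta in dimension greater than one.

\section{Main Theorem}

The heuristic above is easy to justify for points of small height. For a given point of large height, we can still show that the number of forms taking a square value there is at most about the square root of the number of all forms. This is enough to handle all points of height up to roughly $B^{g/2}$. When $g$ is large, our height bound will show that no other points occur.

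We use the following notation.

\medskip

\noindent
\begin{tabular}{lp{4in}}
$g$, $n$ & An integer $g\geq 2$, and $n=2g+2$\\
$f$ & A binary form $\sum_{i=0}^n f_ix^iz^{n-i}$ with $f_i\in\Z$\\
$\|f\|$ & The maximum of the $|f_i|$\\
$\Delta(f)$ & The discriminant of $f$\\
$C_f$ & The smooth projective curve $y^2=f(x,z)$, for $\Delta(f)\neq0$\\
$B$ & A positive integer\\
$\F(B)$ & The set of $f$ with $\|f\|\leq B$ and $\Delta(f)\neq 0$\\
$P$ & A point of $\PP^1(\Q)$, written as a pair $(a,b)$ of coprime integers\\
$H(P)$ & The height $\max\{|a|,|b|\}$\\
$h$ & The absolute logarithmic Weil height, so that $h(P)=\log H(P)$\\
$\gamma(P)$ & The mean value of $(\sum_i t_ia^ib^{n-i})_+^{-1/2}$ for $t\in[-1,1]^{n+1}$, where $s_+^{-1/2}$ is $s^{-1/2}$ if $s>0$ and $0$ otherwise\\
$\gamma_g$ & The sum of $\gamma(P)$ over all $P\in\PP^1(\Q)$
\end{tabular}

\medskip

The rational points of $C_f$ above $P$ correspond to the integers $y$ with $y^2=f(P)$. We count zero as a square. Implied constants may depend on $g$ and $\epsilon$, and on nothing else.

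For an algebraic number $\lambda\neq 0,1$, let $K=\Q(\lambda)$, let $d_K$ be the discriminant of $K$, and put
\[
\cond(\lambda)=\frac{1}{[K:\Q]}\Bigl(\log|d_K|+\sum_{\mathfrak p}\log N(\mathfrak p)\Bigr),
\]
where $\mathfrak p$ runs over the primes of $K$ at which $\lambda$ or $1-\lambda$ is not a unit.

\begin{ineq}[$abc$ in bounded degree]\label{abc}
For every $D\geq1$ and $\epsilon>0$ there is a constant $C(D,\epsilon)$ such that
\[
h(\lambda)\leq(1+\epsilon)\cond(\lambda)+C(D,\epsilon)
\]
for all algebraic numbers $\lambda\neq0,1$ of degree at most $D$.
\end{ineq}

This follows in a standard way from Vojta's height inequality for points of bounded degree on projective curves, applied to the point $(\lambda^{1/N},(1-\lambda)^{1/N})$ on a Fermat curve of large degree $N$; see \cite{Vo}. Our main result is the following.

\begin{thm}\label{main}
Assume Inequality~\ref{abc}, and let $g\geq 319$. Then
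\begin{enumerate}
\item\label{points}
\[
\frac{1}{\#\F(B)}\sum_{f\in\F(B)}\#C_f(\Q)=\gamma_gB^{-1/2}+O(B^{-9/10}),
\]
\item\label{curves}
\[
\frac{\#\{f\in\F(B)\mid C_f(\Q)\neq\emptyset\}}{\#\F(B)}=\frac{\gamma_g}{2}B^{-1/2}+O(B^{-9/10}).
\]
\end{enumerate}
\end{thm}

In the definition of $\gamma(P)$, one of $t_0$ and $t_n$ has coefficient $H(P)^n$. Integrating over that variable first gives
\begin{equation}\label{gamma}
\gamma(P)\ll H(P)^{-n/2}.
\end{equation}
There are $O(H)$ points of height exactly $H$, so the series for $\gamma_g$ converges. Its sum is positive, since $\gamma((1,0))=1$. For $g=2$ it is the constant in Stoll's conjecture.

The $abc$ inequality enters only through the next theorem, which holds in every genus and is proved in Section~\ref{secheight}.

\begin{thm}\label{height}
Assume Inequality~\ref{abc}. Let $g\geq2$ and $\epsilon>0$, and suppose that $\Delta(f)\neq0$. If $f(P)$ is a nonzero square, then
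\begin{equation}\label{sharp}
h(P)\leq\frac{1+\epsilon}{n}\bigl(80\log|\Delta(f)|+15\log\|f\|\bigr)+O(1).
\end{equation}
If $f(P)=0$, then $H(P)\leq\|f\|$. In both cases,
\begin{equation}\label{poly}
H(P)\ll\|f\|^{160-145/n+\epsilon}.
\end{equation}
\end{thm}

We prepare for the proof of Theorem~\ref{main} with two counting lemmas. The first is the familiar divisor function argument for squares in a progression.

\begin{lem}\label{squares}
Let $M\geq1$, and let $V$ be a nonempty set of integers in $[-M,M]$. Then every integer translate of $V$ contains $O(\#(V-V)^{1/2}M^\epsilon)$ squares.
\end{lem}

\begin{proof}
Suppose that a translate contains $r$ squares. They form $r(r-1)$ ordered pairs of distinct squares, and the difference of each pair is a nonzero element $d$ of $V-V$. A representation $d=y^2-y'^2$ is determined by the divisor $y-y'$ of $d$, so each $d$ arises $O(M^\epsilon)$ times.
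\end{proof}

By a \emph{box} we mean a set of forms in which each coefficient $f_i$ runs independently over a finite interval of integers. The number of integers in that interval is the $i$th \emph{side} of the box. We call positive integers $T_0,\ldots,T_n$ \emph{admissible} for $P$ if the map $G\mapsto G(P)$ is injective on the box $0\leq G_i<T_i$.

If $H(P)=|a|\geq2$, then any choice with $T_i\leq H(P)$ for all $i<n$ is admissible. Indeed, $ab\neq0$, so a nontrivial relation $\sum d_ia^ib^{n-i}=0$ has at least two nonzero terms. The first nonzero $d_i$ then has $i<n$ and is divisible by $a$, which is impossible if $|d_i|<T_i$. In the same way, if $H(P)=|b|\geq2$, then any choice with $T_i\leq H(P)$ for all $i>0$ is admissible.

\begin{lem}\label{box}
Let $T_0,\ldots,T_n$ be admissible for $P$, and let $T$ be their product. Let $\mathcal B$ be a box whose $i$th side is at least $T_i$ for every $i$. Then the proportion of $f\in\mathcal B$ for which $f(P)$ is a square is $O(T^{-1/2}(TH(P))^\epsilon)$.
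\end{lem}

\begin{proof}
Let $\mathcal G$ be the box $0\leq G_i<T_i$, and let $V=\{G(P)\mid G\in\mathcal G\}$. Then $\#(V-V)\leq2^{n+1}T$, and the elements of $V$ are $O(TH(P)^n)$. By admissibility and Lemma~\ref{squares}, each translate of $\mathcal G$ contains $O(T^{1/2}(TH(P))^\epsilon)$ forms with a square value at $P$. The box $\mathcal B$ is covered by at most $2^{n+1}\#\mathcal B/T$ translates of $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Call $P$ \emph{small} if $H(P)\leq B^{1/n}$. There are $O(B^{2/n})$ small points. The forms with $\Delta(f)=0$ lie on a hypersurface, so $O(B^n)$ of them have $\|f\|\leq B$, and
\begin{equation}\label{total}
\#\F(B)=(2B)^{n+1}+O(B^n).
\end{equation}

We first count the rational points above a small point $P$, as in \cite[\S3]{St}. By symmetry we may suppose that $H(P)=|a|$. Put $q=a^n$, so that $1\leq q\leq B$, and put
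\[
E=y^2-\sum_{i<n}f_ia^ib^{n-i}.
\]
The pairs $(f,y)$ with $\|f\|\leq B$ and $y^2=f(P)$ correspond to the integer points with $E\equiv0\pmod q$ in the region
\[
\mathcal R=\{(y,f_0,\ldots,f_{n-1})\in\R\times[-B,B]^n\mid |E|\leq qB\}.
\]
Since $b$ is prime to $q$, the congruence holds on exactly $q^n$ of the $q^{n+1}$ residue classes modulo $q$. The region $\mathcal R$ lies in a cube of side $O(B)$ and is defined by $O(1)$ inequalities of degree at most two. By Davenport's lemma \cite{Da}, the number of integer points in a bounded region so defined differs from its volume by $O(1+v)$, where $v$ is the largest volume of its projections to proper coordinate subspaces. After rescaling by $q$, this shows that each residue class contains $q^{-n-1}\vol\mathcal R+O((B/q)^n)$ points of $\mathcal R$. Replacing the variable $y$ by $f_n=E/q$ on each of the halves $y>0$ and $y<0$, we find that
\[
\vol\mathcal R=q\int_{[-B,B]^{n+1}}f(P)_+^{-1/2}\,df_0\cdots df_n=q(2B)^{n+1}\gamma(P)B^{-1/2}.
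\]
So the number of pairs $(f,y)$ is $(2B)^{n+1}\gamma(P)B^{-1/2}+O(B^n)$. Those with $\Delta(f)=0$ or $y=0$ number $O(B^n)$. Now sum over the small points, and use \eqref{gamma} to complete the series. The number of rational points above small points, on all the curves $C_f$ with $f\in\F(B)$, is
\begin{equation}\label{small}
(2B)^{n+1}\gamma_gB^{-1/2}+O(B^{n+2/n}).
\end{equation}

Next, suppose that $P$ is not small, so that $H(P)\geq2$. We may apply Lemma~\ref{box} to the box $\|f\|\leq B$ with one of $T_0,T_n$ equal to $B$ and all the other $T_i$ equal to $\min\{B,H(P)\}$. The points with $B^{1/n}<H(P)\leq B$ therefore contribute
\[
\ll B^{-1/2+\epsilon}\sum_{H>B^{1/n}}H^{1-n/2}\ll B^{-1+2/n+\epsilon}
\]
to the average in (\ref{points}). By Theorem~\ref{height}, only $O(B^{320-290/n+\epsilon})$ further points $P$ need to be considered, and they all have height $O(B^{160})$. Each has $T=B^{n+1}$, so together they contribute
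\[
\ll B^{320-290/n-(n+1)/2+2\epsilon}.
\]
The quantity $320-290/n-(n+1)/2$ is less than $-0.95$ at $n=640$, and it decreases for $n\geq640$. Thus the points that are not small contribute $O(B^{-9/10})$. Together with \eqref{total} and \eqref{small}, this proves (\ref{points}).

For (\ref{curves}), we may again discard the points that are not small. Let $r(f)$ be the number of small $P$ for which $f(P)$ is a square. The sum of $r(f)$ over $\F(B)$ is half of \eqref{small}, with the same error term. For $r\geq1$ we have $0\leq r-1\leq r(r-1)$, so it remains to bound the sum of $r(f)(r(f)-1)$.

Let $P\neq P'$ be small. There are integral forms $G$ and $G'$ of degree $n$, with coefficients at most $B^{1/n}$ in absolute value, such that
\[
G(P)\neq0,\quad G(P')=0,\quad G'(P)=0,\quad G'(P')\neq0.
\]
To obtain them, multiply the primitive linear form vanishing at one point by $x^{n-1}$ or $z^{n-1}$. Put $T=\lfloor B^{1-1/n}\rfloor$. Every $f$ with $\|f\|\leq B$ can be written in $T^2$ ways as $\tilde f+sG+s'G'$, with integers $0\leq s,s'<T$ and $\|\tilde f\|\leq3B$. For fixed $\tilde f$, the value $f(P)$ depends only on $s$, and $f(P')$ depends only on $s'$. By Lemma~\ref{squares}, both are squares for $O(TB^\epsilon)$ pairs $(s,s')$. Hence $O(B^{n+1+\epsilon}/T)$ forms in $\F(B)$ take square values at both $P$ and $P'$. Summing over the $O(B^{4/n})$ pairs of small points gives
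\[
\sum_{f\in\F(B)}r(f)(r(f)-1)\ll B^{n+5/n+\epsilon},
\]
and (\ref{curves}) follows.
\end{proof}

A positive proportion of the curves $C_f$ of a given genus have points over every completion of $\Q$ (see \cite[\S9]{PS1} and \cite{Bh}). We therefore obtain the following.

\begin{cor}
Assume Inequality~\ref{abc}, and let $g\geq319$. Among the $f\in\F(B)$ for which $C_f$ is everywhere locally soluble, the proportion for which $C_f$ violates the Hasse principle is $1-O(B^{-1/2})$.
\end{cor}

\section{The Height Bound}\label{secheight}

We now prove Theorem~\ref{height}. To $P$ and five roots of $f$ we attach the cross-ratio $\lambda$ of four square roots. On average, its height is at least about $\frac14h(P)$, while the primes of good reduction contribute at most about $\frac3{16}h(P)$ to its conductor. Inequality~\ref{abc} forces the other primes to make up the difference.

Suppose that $\Delta(f)\neq0$ and that $f(P)$ is a nonzero square. We add the following to our notation.

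\medskip

\noindent
\begin{tabular}{lp{3.6in}}
$[Q,Q']$ & The determinant of two vectors $Q,Q'\in\overline{\Q}^2$\\
$Q_1,\ldots,Q_n$ & Vectors over the splitting field of $f$ such that $f=\prod_i[\,\cdot\,,Q_i]$; we call them the \emph{roots}\\
$h(Q)$ & The height of the point of $\PP^1$ defined by $Q$\\
$(R_0,\ldots,R_4)$ & An ordered $5$-tuple of distinct roots\\
$u_1,\ldots,u_4$ & Square roots of the numbers $[P,R_j]/[R_0,R_j]$, for $j=1,\ldots,4$\\
$L$ & A number field containing the coordinates of the roots and the $u_j$ for every $5$-tuple\\
$D$ & The integer $16\cdot n!$
\end{tabular}

\medskip

We have $\Delta(f)=\pm\prod_{i\neq j}[Q_i,Q_j]$. Gauss's lemma and the usual bound for the Mahler measure give
\begin{equation}\label{mahler}
\sum_{i=1}^nh(Q_i)\leq\log\|f\|+O(1).
\end{equation}
The $u_j$ are nonzero, and the Pl\"ucker relation shows that for $i\neq j$,
\begin{equation}\label{plucker}
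u_i^2-u_j^2=\frac{[P,R_0][R_i,R_j]}{[R_0,R_i][R_0,R_j]}\neq0.
\end{equation}
For $u=(u_1,u_2,u_3,u_4)$, define
\begin{align*}
A_1(u)&=(u_1-u_2)(u_3-u_4),\\
A_2(u)&=(u_1-u_3)(u_4-u_2),\\
A_3(u)&=(u_1-u_4)(u_2-u_3).
\end{align*}
These three numbers are nonzero and have sum zero. Put $\lambda=-A_1/A_3$, so that $1-\lambda=-A_2/A_3$. Then $\lambda\neq0,1$, and $\lambda$ has degree at most $D$.

Keeping $u_1$ fixed and changing the signs of $u_2$, $u_3$, $u_4$, we obtain eight vectors $u$, and hence eight values of $\lambda$ counted with multiplicity, for each $5$-tuple. We write $\langle\,\cdot\,\rangle$ for the average over these eight choices. Rescaling the $R_j$ multiplies all the $u_j^2$ by a common factor, and so it does not change the eight values.

\begin{lem}\label{lower}
For every $5$-tuple,
\[
\langle h(\lambda)\rangle\geq\frac14h(P)-\frac14h(R_0)-\frac18\sum_{j=1}^4h(R_j)-O(1).
\]
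\end{lem}

\begin{proof}
Let $|\cdot|$ be an absolute value of $L$ extending one of the standard absolute values of $\Q$, and put $M(u)=\max_k|A_k(u)|$. Let $s\geq t$ be the two numbers $|u_1\pm u_2|$, and let $s'\geq t'$ be the two numbers $|u_3\pm u_4|$. Among the eight vectors, choose $u$ with $|u_1-u_2|=t$ and $|u_3-u_4|=t'$, and let $u'=(u_1,u_2,-u_3,-u_4)$. Then $|A_1(u)|=|A_1(u')|=tt'$. On the other hand,
\[
A_2(u)-A_2(u')+A_3(u')-A_3(u)=2(u_1+u_2)(u_3+u_4).
\]
So one of $M(u)$ and $M(u')$ is at least $c\,ss'$, where $c=1/2$ in the archimedean case and $c=|2|$ otherwise. Using $M\geq|A_1|$ for the other seven vectors, we get
\[
\prod M(u)\geq c\,\frac st\,\frac{s'}{t'}\prod|A_1(u)|,
\]
where the products run over all eight vectors.

Take logarithms and sum over the places of $L$ with the usual weights. The last product disappears by the product formula, and the constants $c$ contribute $O(1)$. Each $M(u)$ contributes $h(A_1:A_2:A_3)=h(\lambda)+O(1)$. The factor $s/t$ contributes
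\[
2h\left(\frac{u_1+u_2}{u_1-u_2}\right)=h(u_1^2/u_2^2)+O(1),
\]
and similarly for $s'/t'$. Thus
\[
8\langle h(\lambda)\rangle\geq h(u_1^2/u_2^2)+h(u_3^2/u_4^2)-O(1).
\]
By Cramer's rule,
\[
[R_1,R_2]P=u_2^2[R_0,R_2]R_1-u_1^2[R_0,R_1]R_2,
\]
and so $h(P)\leq h(u_1^2/u_2^2)+h(R_0)+h(R_1)+h(R_2)+O(1)$. The same holds with the indices $3,4$ in place of $1,2$, and the lemma follows.
\end{proof}

We estimate the conductor one prime at a time. A prime $p\leq D$ contributes $O(1)$ to $\cond(\lambda)$, by the standard bound for the different \cite[III, \S6]{Se}. Let $p>D$. Then $p$ is at most tamely ramified in $\Q(\lambda)$. For $\xi\in\overline{\Q}_p\setminus\{0,1\}$, let $e$ be the ramification index of $\Q_p(\xi)/\Q_p$, and put
\[
w(\xi)=\begin{cases}1-1/e&\text{if $\xi$ and $1-\xi$ are units,}\\ 1&\text{otherwise.}\end{cases}
\]
A prime of $\Q(\lambda)$ above $p$, with ramification index $e$ and residue degree $r$, corresponds to $er$ embeddings into $\overline{\Q}_p$. It has norm $p^r$ and contributes $p^{r(e-1)}$ to the discriminant. Therefore the contribution of $p$ to $\cond(\lambda)$ is $\log p$ times the average of $w(\iota\lambda)$ over the embeddings $\iota\colon L\to\overline{\Q}_p$.

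For the next two lemmas, fix $p>D$ and one such embedding, and omit it from the notation. Let $v$ be the valuation with $v(p)=1$. For a root $Q$, let $Q^*$ be a scalar multiple of $Q$ with one coordinate equal to $1$ and the other integral. Let $e(Q)$ be the ramification index of $\Q_p(Q^*)/\Q_p$. By Gauss's lemma, $f=c\prod_Q[\,\cdot\,,Q^*]$, where $v(c)=\min_iv(f_i)$ is a nonnegative integer. Define the nonnegative numbers
\[
\delta(Q)=v(c)+\sum_{R\neq Q}v([Q^*,R^*]),\qquad\mu(Q)=v([P,Q^*]),
\]
where $R$ runs over the other roots. Then
\begin{equation}\label{sums}
\sum_Q\delta(Q)\leq v(\Delta(f)),\qquad v(c)+\sum_Q\mu(Q)=v(f(P))\in2\Z.
\end{equation}

\begin{lem}\label{oneroot}
Let $Q$ be a root.
\begin{enumerate}
\item\label{la} We have $\delta(Q)\geq1-1/e(Q)$.
\item\label{lb} If $\delta(Q)>0$, then $\delta(Q)\geq1/2$.
\item\label{lc} If $\delta(Q)>0$ and $\mu(Q)>0$, then $\delta(Q)\geq1$.
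\end{enumerate}
\end{lem}

\begin{proof}
If $v(c)>0$, then $\delta(Q)\geq1$ and all three statements are clear. Suppose that $v(c)=0$. Since $p>n$, the reduction of $f$ does not vanish on all of $\PP^1(\mathbb F_p)$. After a change of variables in $\mathrm{SL}_2(\Z_p)$, we may therefore assume that $F(x)=f(x,1)$ has degree $n$ and unit leading coefficient. Then $Q$ corresponds to an integral root $\theta$ of $F$, and $\delta(Q)=v(F'(\theta))$.

The minimal polynomial $G$ of $\theta$ divides $F$ in $\Z_p[x]$, so $G'(\theta)$ divides $F'(\theta)$. The different of $\Q_p(\theta)$ divides $G'(\theta)$ and has valuation at least $1-1/e(Q)$. This proves (\ref{la}). If $e(Q)\geq2$, then (\ref{lb}) follows from (\ref{la}). If $e(Q)=1$, it holds because $\delta(Q)$ is an integer.

For (\ref{lc}), write $P=(a,b)$ in the new coordinates. Since $v(a-b\theta)=\mu(Q)>0$, the coordinate $b$ is a unit. Put $x_0=a/b$ and $\tau=\theta-x_0$, and write
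\[
F(x_0+x)=\sum_jc_jx^j,\qquad c_j\in\Z_p.
\]
Let $\mu=v(\tau)=\mu(Q)$. By \eqref{sums}, $v(c_0)$ is positive and even, so $v(c_0)\geq2$. Also $c_1=F'(x_0)$ has the same reduction as $F'(\theta)$, so $v(c_1)\geq1$. Hence the least $k$ for which $c_k$ is a unit satisfies $k\geq2$. In the equation $\sum c_j\tau^j=0$, the terms with $j\geq k$ have a sum of valuation exactly $k\mu$, and the other terms have valuation at least $\min\{2,1+\mu\}$. So $k\mu\geq2$ or $k\mu\geq1+\mu$, and in either case $(k-1)\mu\geq1$. Every term of $F'(\theta)=\sum jc_j\tau^{j-1}$ now has valuation at least $1$.
\end{proof}

\begin{lem}\label{local}
For every $5$-tuple,
\[
\langle w(\lambda)\rangle\leq\sum_{j=0}^4\delta(R_j)+\frac3{16}\mu(R_0).
\]
\end{lem}

\begin{proof}
Since $w\leq1$, we may assume that $\sum_j\delta(R_j)<1$. Then $v(c)=0$, and by Lemma~\ref{oneroot}(\ref{lb}) at most one $\delta(R_j)$ is positive. It follows that the $[R_i^*,R_j^*]$ with $i\neq j$ are all units. We use the vectors $R_j^*$ to define the $u_j$. Thus $v(u_j^2)=\mu(R_j)$ for $1\leq j\leq4$, and \eqref{plucker} gives
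\begin{equation}\label{diff}
v(u_i^2-u_j^2)=\mu(R_0)\qquad(i\neq j).
\end{equation}

Suppose that $\mu(R_j)>0$ for some $j$ with $0\leq j\leq4$. Then $\delta(R_j)=0$ by Lemma~\ref{oneroot}(\ref{lc}), so no other root has the same reduction in $\PP^1$ as $R_j$. Since $P$ does have this reduction, $\mu(Q)=0$ for all roots $Q\neq R_j$. By \eqref{sums}, $\mu(R_j)$ is an even integer.

It follows that in all cases each $u_j$ is a power of $p$ times a square root of a unit of the field $K=\Q_p(R_0^*,\ldots,R_4^*)$. As $p$ is odd, $K(u_1,\ldots,u_4)$ is unramified over $K$. By Lemma~\ref{oneroot}(\ref{la}), at most one of the fields $\Q_p(R_j^*)$ is ramified, so $K$ has ramification index $\max_je(R_j)$. The same lemma now shows that, for each choice of signs, the ramification index $e$ of $\Q_p(\lambda)$ satisfies
\[
1-1/e\leq\sum_{j=0}^4\delta(R_j).
\]
It remains to show that the proportion of sign choices for which $\lambda$ or $1-\lambda$ is not a unit is at most $\frac3{16}\mu(R_0)$.

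If $\mu(R_0)=0$, then \eqref{diff} shows that the integral elements $u_i\pm u_j$ are all units. So $\lambda$ and $1-\lambda$ are always units.

If $\mu(R_0)>0$, then $\mu(R_0)\geq2$ and the $u_j$ are units. By \eqref{diff}, each $u_j$ has the same reduction as exactly one of $u_1$ and $-u_1$. This divides $\{1,2,3,4\}$ into two classes. The valuation of $u_i-u_j$ is $\mu(R_0)$ if $i\neq j$ lie in the same class, and it is $0$ otherwise. If the classes have sizes $4$ and $0$, then $A_1,A_2,A_3$ all have valuation $2\mu(R_0)$. If they have sizes $3$ and $1$, then $A_1,A_2,A_3$ all have valuation $\mu(R_0)$. In both cases $\lambda$ and $1-\lambda$ are units. The classes have sizes $2$ and $2$ for three of the eight choices of signs, and $\frac38\leq\frac3{16}\mu(R_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
Suppose first that $f(P)\neq0$, as above. Let $\overline h$ and $\overline c$ be the averages of $h(\lambda)$ and $\cond(\lambda)$ over all $5$-tuples and all choices of signs. Each entry of a $5$-tuple is equally distributed among the $n$ roots. So Lemma~\ref{lower} and \eqref{mahler} give
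\begin{equation}\label{hbar}
\overline h\geq\frac14h(P)-\frac3{4n}\log\|f\|-O(1).
\end{equation}

For each $p>D$ and each embedding, the average of $\sum_j\delta(R_j)$ over the $5$-tuples is at most $\frac5nv(\Delta(f))$, by \eqref{sums}. For a fixed root $R_0$, average $\mu(R_0)\log p$ over the embeddings of $L$ into $\overline{\Q}_p$, and sum over $p>D$. By the product formula for $[P,R_0]\neq0$, the result is at most $h(P)+h(R_0)+\log2$. Lemma~\ref{local} and \eqref{mahler} therefore give
\begin{equation}\label{cbar}
\overline c\leq\frac5n\log|\Delta(f)|+\frac3{16}h(P)+\frac3{16n}\log\|f\|+O(1).
\end{equation}

By Inequality~\ref{abc}, we have $\overline h\leq(1+\epsilon)\overline c+O(1)$. Substituting \eqref{hbar} and \eqref{cbar} and multiplying by $16$, we obtain
\[
(1-3\epsilon)h(P)\leq\frac{80(1+\epsilon)}n\log|\Delta(f)|+\frac{15+3\epsilon}n\log\|f\|+O(1).
\]
Since $\epsilon>0$ is arbitrary, this proves \eqref{sharp}. The bound \eqref{poly} follows because $|\Delta(f)|\ll\|f\|^{2n-2}$.

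Finally, if $f(P)=0$ and $ab\neq0$, then $a$ divides the first nonzero coefficient of $f$ and $b$ divides the last. If $ab=0$, then $H(P)=1$. In either case $H(P)\leq\|f\|$, which implies \eqref{poly}.
\end{proof}

\section{Monic Curves}

The same method applies to curves $y^2=F(x)$ with $F$ monic. Such a curve has one rational point at infinity if $\deg F$ is odd and two if $\deg F$ is even, and we show that it usually has no others. We keep the earlier notation and add the following.

\medskip

\noindent
\begin{tabular}{lp{3.9in}}
$m$ & One of the integers $2g+1$ and $2g+2$\\
$F$ & A polynomial $x^m+a_1x^{m-1}+\cdots+a_m$ with $a_k\in\Z$\\
$\M_m(B)$ & The set of $F$ with distinct roots and $|a_k|\leq B^k$ for all $k$\\
$\M_m^0(B)$ & The subset of $\M_m(B)$ on which $a_1=0$
\end{tabular}

\medskip

\begin{thm}\label{monic}
Assume Inequality~\ref{abc}, and let $g\geq319$. The proportion of $F\in\M_m(B)$ for which $y^2=F(x)$ has a solution $(x,y)\in\Q^2$ is $O(B^{-g/2})$. The same holds for $\M_m^0(B)$.
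\end{thm}

\begin{proof}
Put $f(x,z)=z^nF(x/z)$, so that $f_{m-k}=a_k$. In either family these forms fill all but a proportion $O(1/B)$ of a box $\mathcal B$, so it is enough to estimate proportions in $\mathcal B$. A solution gives a point $P=(a,b)$ with $b\neq0$ for which $f(P)$ is a square.

Since $F$ is monic, $\Delta(f)$ is the discriminant of $F$ up to sign. The roots of $F$ are $O(B)$, so $|\Delta(f)|\ll B^{m(m-1)}$. Also $\|f\|\leq B^m$. For large $B$, Theorem~\ref{height} therefore gives
\[
H(P)\leq B^\kappa,\qquad\text{where }\kappa=\frac mn(80m-65)+1>m.
\]

If $H(P)\leq B$, take $T_0=B^m$ and $T_i=1$ for $i>0$. This choice is admissible because $b\neq0$. By Lemma~\ref{box}, these points account for a proportion $O(B^{2-m/2+\epsilon})$ of $\mathcal B$, which is $O(B^{-g/2})$.

If $H(P)>B$, take $T_{m-k}=\min\{B^k,H(P)\}$ for $2\leq k\leq m$, and take the other $T_i$ equal to $1$. This choice is admissible because no $T_i$ exceeds $H(P)$. For $1\leq t\leq\kappa$, Lemma~\ref{box} shows that the points with $B^t<H(P)\leq2B^t$ account for a proportion $O(B^{\phi(t)+\epsilon})$, where
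\[
\phi(t)=2t-\frac12\sum_{k=2}^m\min\{k,t\}.
\]
Only $O(\log B)$ such ranges are needed, so it suffices to show that $\phi(t)\leq-g/2-1$ on $[1,\kappa]$. As $\phi$ is convex, we need only check the endpoints. We have $\phi(1)=2-(m-1)/2\leq2-g$, and
\[
\phi(\kappa)=2\kappa-\frac{(m-1)(m+2)}4.
\]
If $m=n\geq640$, then $\kappa=80(m-1)+16$, and
\[
\phi(\kappa)=32-\frac{(m-1)(m-638)}4\leq32-g.
\]
If $m=n-1\geq639$, then $80m-65\geq79n$. So $\kappa\leq80(m-1)-63$, and
\[
\phi(\kappa)\leq-126-\frac{(m-1)(m-638)}4\leq-126-\frac g2.
\]
All three bounds are at most $-g/2-1$.
\end{proof}

\begin{rem}
The coefficient of the discriminant in Inequality~\ref{abc} affects only the numerical constants. Suppose that the inequality is known only with $\log|d_K|$ replaced by $A\log|d_K|$, where $A\geq1$ is independent of $D$ and $\epsilon$. Then the term $1-1/e$ in $w$ is multiplied by $A$, so that $w\leq A$, and the proof of Lemma~\ref{local} goes through with $A\delta$ in place of $\delta$. This gives \eqref{sharp} with $80A$ in place of $80$, and the proofs of Theorems~\ref{main} and~\ref{monic} then apply to all $g\geq320A$.
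\end{rem}

\end{document}
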